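# Training one ReLU is hard to approximate: a short proof without PCPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manurangsi and Reichman proved that the least squared error of a single ReLU on $m$ samples in $\mathbb R^n$ is NP-hard to compute, and even to approximate within a factor $(nm)^{1/(\log\log nm)^{O(1)}}$. Their proof of inapproximability rests on a low-error PCP. We give an elementary reduction from Subset Sum, consisting of two short lemmas. It yields the larger factor $(nm)^\gamma$ for every fixed $\gamma<1/16$.

## 1. Introduction

Write $[s]_+=\max(0,s)$. Given samples $(x_1,y_1),\dots,(x_m,y_m)\in\mathbb Q^n\times\mathbb Q$, the *error* of weights $w\in\mathbb R^n$ and bias $b\in\mathbb R$ is

$$\sum_{j=1}^m\big([\langle w,x_j\rangle+b]_+-y_j\big)^2 .$$

Let OPT be its infimum. The bias may be free or fixed to $0$. We treat both versions at once.

### Previous results

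The main hardness theorem of Manurangsi and Reichman [MR, Theorems 1 and 2], restated as Theorem 1 of [GKMR], says that OPT is NP-hard to compute and NP-hard to approximate within $(nm)^{1/(\log\log nm)^{O(1)}}$. To my knowledge, this is the best factor previously proved, and theirs is the only proof. It has three stages:

1. The PCP of Dinur, Harsha and Kindler [DHK], with polynomially small error and $(\log\log n)^{O(1)}$ queries.
2. The reduction of Dinur and Safra [DS] from PCPs to minimum-weight satisfiability of monotone circuits.
3. A reduction from monotone circuits to ReLU training, with an induction that controls numerical error and a separate treatment of the bias.

Exact NP-hardness was also proved by Dey, Wang and Xie [DWX] and by Froese, Hertrich and Niedermeier [FHN]. In addition, [DWX] gives a polynomial-time $m$-approximation and points out the gap between this bound and the hardness factor of [MR].

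### What is new

**Theorem 1.** *Fix $0<\gamma<1/16$. There is a deterministic polynomial-time map from Subset Sum instances to integer samples and an integer $K\ge1$ such that:*

- *if the instance is solvable, some weights with bias $0$ have error $K$;*
- *otherwise $\mathrm{OPT}>(nm)^\gamma K$, even when the bias is free.*

*Hence OPT is NP-hard to approximate within $(nm)^\gamma$, with or without a bias.*

This implies Theorems 1 and 2 of [MR]. Together with [DWX], it shows that the best polynomial-time approximation ratio is $m^{\Theta(1)}$, unless P = NP.

The proof replaces stages 1 and 2 by one short induction (Lemma 2). It replaces the error analysis of stage 3 by the pigeonhole principle (Lemma 3). It uses only two outside facts: Subset Sum is NP-hard [Kar], and the $j$-th prime is $O(j\log j)$ (Chebyshev).

Section 5, which is not needed for Theorem 1, contains extensions and brief proofs of the exact hardness statements of [MR]. The learning algorithms of [MR] are not considered here.

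**Credit for ideas.** Fingerprinting modulo primes is classical; see [KR]. Barto and Kozik [BK] proved a PCP-free gap theorem measured by list sizes, for constant gaps. Marx [Mar] used injective hashing to create gaps for parameterized monotone circuit problems. PCP-free polynomial gaps were recently obtained for codes and lattices by an algebraic method; see [Son] and the exposition [Gao]. The samples (R) and (C) in Section 3 are the gate and input gadgets of [MR], and (A) follows their way of fixing constants and the bias. No result of these papers is used.

## 2. A gap from Subset Sum

An instance of Subset Sum consists of nonnegative integers $a_1,\dots,a_h,t$. It is *solvable* if $t$ is a subset sum of $a_1,\dots,a_h$. By appending zeros to the list, we may assume that $h$ exceeds any given constant and that $t$ and $\sum_i a_i$ are at most $2^h$.

Let $\ell$ be a positive integer, let $k=3h^2\ell^2$, and let $P$ be the set of the first $2k$ primes. The *moduli* are the numbers $p$ and $pq$ with $p,q\in P$, where $p=q$ is allowed.

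We record lists of partial sums modulo every modulus. A *table* is a family of sets $L_i(d)\subseteq\mathbb Z/d\mathbb Z$, one for each $0\le i\le h$ and each modulus $d$, such that

- **(a)** $L_0(d)\subseteq\{0\}$ and $t\bmod d\in L_h(d)$;
- **(b)** $L_i(d)\subseteq L_{i-1}(d)+\{0,a_i\}$ for $i\ge1$;
- **(c)** $L_i(pq)\bmod p=L_i(p)$ for all $i$ and all $p,q\in P$.

Its *cost* is $\sum_{i=1}^h\sum_{p\in P}|L_i(p)|$.

**Lemma 2.** *If the instance is solvable, some table has cost $2hk$. If some table has cost at most $\ell k$, the instance is solvable.*

The idea is to lift the lists to true subset sums, one step at a time. The number of lifted sums could double at each step. But the modulus $pq$ forces $p$ and $q$ to keep the same sums, so the cost bound keeps their number small.

*Proof.* Given a solution with partial sums $0=s_0,s_1,\dots,s_h=t$, take $L_i(d)=\{s_i\bmod d\}$. This is a table of cost $2hk$.

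Now take a table of cost at most $\ell k$. We construct sets $S_i$ of subset sums of $a_1,\dots,a_i$ and sets $P_i\subseteq P$ such that

$$|S_i|\le\ell,\qquad |P_i|\ge 2k-\frac{ik}{h},\qquad L_i(pq)\subseteq S_i\bmod pq\quad\text{for all }p,q\in P_i. \tag{1}$$

By (a), we can start with $S_0=\{0\}$ and $P_0=P$. For $1\le i\le h$, put $T=S_{i-1}+\{0,a_i\}$.

*Choosing $P_i$.* The set $T\cup\{t\}$ has at most $2\ell+1$ elements, so it has at most $\ell(2\ell+1)\le3\ell^2$ positive differences. Each difference is at most $2^h$ and so has at most $h$ prime factors. Remove these at most $3h\ell^2=k/h$ primes from $P_{i-1}$ to get $P_i$. Then $|P_i|\ge 2k-ik/h\ge k$, and

$$\text{reduction modulo any }p\in P_i\text{ is injective on }T\cup\{t\}. \tag{2}$$

*Choosing $S_i$.* For a modulus $d$, let $T_d=\{s\in T: s\bmod d\in L_i(d)\}$. Take $p,q\in P_i$. By (b) and the induction hypothesis, $L_i(pq)\subseteq T\bmod pq$. Therefore

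$$L_i(pq)=T_{pq}\bmod pq,\qquad\text{and by (c),}\qquad L_i(p)=T_{pq}\bmod p. \tag{3}$$

By (2), the second equation gives $T_p=T_{pq}$. By symmetry, $T_q=T_{pq}$. So the sets $T_p$ and $T_{pq}$, for $p,q\in P_i$, are all the same set. Call it $S_i$.

The inclusion in (1) follows from (3). By (2) and (3), $|L_i(p)|=|S_i|$ for each of the at least $k$ primes in $P_i$. The cost is therefore at least $k|S_i|$, so $|S_i|\le\ell$. This completes the induction.

Finally, take $p\in P_h$. By (a) and (3), $t\equiv s\pmod p$ for some $s\in S_h$. By (2), $t=s$, so $t$ is a subset sum. ∎

## 3. From tables to a ReLU

Let $V$ consist of a root $\star$ and all triples $(i,d,r)$ with $0\le i\le h$, $d$ a modulus, and $r\in\mathbb Z/d\mathbb Z$. Identify a family of lists with the set

$$X=\{\star\}\cup\{(i,d,r):r\in L_i(d)\}.$$

For $u\in V$ and $A\subseteq V$, the *rule* $u\to A$ says: if $u\in X$, then $X$ contains an element of $A$. Conditions (a)–(c) are exactly the following rules, where each third coordinate is read modulo the second:

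$$
\begin{array}{ll}
\text{(a)} & (0,d,r)\to\emptyset\ \ (r\ne0),\qquad \star\to\{(h,d,t)\};\\[2pt]
\text{(b)} & (i,d,r)\to\{(i-1,d,r),\ (i-1,d,r-a_i)\}\ \ (i\ge1);\\[2pt]
\text{(c)} & (i,pq,r)\to\{(i,p,r)\},\qquad (i,p,r)\to\{(i,pq,r'):r'\equiv r \bmod p\}.
\end{array}
$$

So a table is a set $X\subseteq V$ that contains $\star$ and obeys every rule. Its cost is $|X\cap U|$, where $U=\{(i,p,r):i\ge1,\ p\in P\}$.

Put $N=|V|$ and $M=(5N)^{N+2}$. The ReLU has a weight $w_u$ for each $u\in V$ and one more weight $z$. For a linear form $\lambda$ in the weights, let $[\lambda+b]_+\approx y$ denote the sample whose vector is the coefficient vector of $\lambda$ and whose label is $y$. The samples are:

$$
\begin{array}{lll}
\text{(A)} & [w_\star+b]_+\approx M,\quad [2w_\star+b]_+\approx 2M,\quad [z+b]_+\approx1; &\\[3pt]
\text{(R)} & \big[w_u-\sum_{v\in A}w_v+b\big]_+\approx0 & \text{for each rule }u\to A;\\[3pt]
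\text{(C)} & [z-w_u+b]_+\approx1 & \text{for each }u\in U.
\end{array}
$$

**Lemma 3.** *If some table has cost $E$, some weights with bias $0$ have error $E$. If some weights and bias have error $E\le N$, some table has cost at most $E$.*

*Proof.* Given a table $X$, set $b=0$ and $z=1$. Set $w_u=M$ for $u\in X$ and $w_u=0$ otherwise. Each sample (C) with $u\in X\cap U$ contributes $1$ to the error, and every other sample is fitted exactly.

Conversely, suppose the error is $E\le N$. Then each sample is fitted to within $\sqrt N\le N$. Since $M>N$, the first two brackets in (A) are positive. Hence $w_\star+b=M+e_1$ and $2w_\star+b=2M+e_2$, with $|e_1|,|e_2|\le N$. Solving these equations, and using the third sample in (A), gives

$$b\ge-3N,\qquad w_\star\ge M-2N,\qquad z+b\le N+1.$$

The $N+1$ intervals $\big((5N)^j,(5N)^{j+1}\big]$, for $1\le j\le N+1$, are disjoint. So one of them, say $(\theta,5N\theta]$, contains none of the $N$ numbers $w_u$. Let $X=\{u\in V:w_u>\theta\}$.

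- *$X$ contains $\star$.* Indeed, $w_\star\ge M-2N>M/5\ge\theta$.
- *$X$ obeys every rule $u\to A$.* If $u\in X$ and $A\cap X=\emptyset$, the bracket in (R) would exceed $5N\theta-N\theta-3N\ge N$. This is impossible, since its label is $0$.
- *$X$ has cost at most $E$.* For each $u\in X\cap U$ we have $w_u>5N>z+b$. So its bracket in (C) is $0$, and that sample contributes $1$ to the error. ∎

## 4. Proof of Theorem 1

Since $\gamma<1/16$, we can fix a positive integer $c$ with $\gamma(16c+19)<c-1$. Use the construction above with $\ell=h^c$, so that $k=3h^{2c+2}$. Put $K=2hk$.

If the instance is solvable, Lemmas 2 and 3 give weights with bias $0$ and error $K$. Suppose it is not solvable. The largest modulus alone shows that $N\ge k^2\ge\ell k$. So the same lemmas rule out error at most $\ell k$, and

$$\mathrm{OPT}\ge\ell k=\tfrac12h^{c-1}K.$$

It remains to bound the size. Each triple, and each rule of a given kind, is specified by an index $i$, at most two primes from $P$, and a residue of size $O(k^2\log^2k)$. Thus

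$$n,m=O(hk^4\log^2k)=O(h^{8c+9}\log^2h).$$

The number $M$ has $O(N\log N)$ bits, so the reduction takes polynomial time. For large $h$ we have $nm\le h^{16c+19}$, and the choice of $c$ gives $(nm)^\gamma<\frac12h^{c-1}$. ∎

## 5. Supplements

### 5.1 Extensions

**An unknown output sign.** As in [MR], the theorem still holds if the unit may be multiplied by $-1$. With that sign, the first sample alone has error at least $M^2>N$.

**Small numbers suffice.** The two large labels can be removed. Let $J=\lceil\log_2M\rceil$, add weights $v_0,\dots,v_{J-1}$, and write $v_J=w_\star$. Replace the first two samples of (A) by

$$[v_0+b]_+\approx7N,\qquad[2v_0+b]_+\approx14N,\qquad[2v_{j-1}-v_j+b]_+\approx0\quad(1\le j\le J).$$

In the first half of Lemma 3, take $v_j=7N\cdot2^j$ and use $v_J$ in place of $M$. In the second half, the same calculation gives $b\ge-3N$ and $v_0\ge5N$. The remaining new samples give $v_j-4N\ge2(v_{j-1}-4N)$, so $w_\star\ge2^JN\ge M$. The rest of the proof is unchanged.

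Both $n$ and $m$ grow by $O(N\log N)$, so $nm\le h^{16c+19}$ still holds for large $h$. Theorem 1 therefore holds with sample vectors in $\{-1,0,1,2\}^n$ and integer labels of size $O(n)$.

**Monotone circuits.** Lemma 2 also shows that the minimum weight of a satisfying assignment of a monotone circuit $C$ is NP-hard to approximate within $|C|^{\Omega(1)}$. Take $\ell=h^2$. Let $g_u^0$ be an input bit for $u\in U$ and the constant $1$ otherwise, and put

$$g_u^{j+1}=g_u^j\wedge\bigwedge_{u\to A}\ \bigvee_{v\in A}g_v^j .$$

The sets $\{u:g_u^j=1\}$ decrease. Within $N$ rounds they reach the largest subset of the initial set that obeys all rules. So $g_\star^N=1$ exactly when the true inputs include $X\cap U$ for some table $X$. To ensure satisfiability, OR this output with the AND of all $|U|>\ell k$ inputs. The circuit has size $h^{O(1)}$, and the gap is $h/2$.

These circuits have unbounded depth, so this does not improve the depth-three bound used in [MR]. The ReLU reduction does not need bounded depth.

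### 5.2 The exact hardness statements

Exact NP-hardness for one unit follows from Theorem 1. It also has a brief direct proof, as does the two-unit theorem [MR, Theorem 6]. Both use the samples $(\pm e_i,1)$ from the proof of the latter theorem, where $e_i$ is the $i$-th unit vector. As in [DWX], the source is a subset-sum problem.

We reduce from Partition [Kar]: given $a\in\mathbb Z^h$, decide whether some $\sigma\in\{\pm1\}^h$ has $\langle a,\sigma\rangle=0$. Start with the samples $(\pm e_i,1)$ for $1\le i\le h$, and $(\pm a,0)$.

**One unit.** Without a bias, the error is

$$h+\sum_i(|w_i|-1)^2+\langle a,w\rangle^2 .$$

So error at most $h$ is attainable exactly when the Partition instance is solvable.

With a bias, add two copies of the sample $(0,0)$ for each $i$. A solution still gives error $h$. The four samples belonging to $i$ contribute

$$G_i=([b+w_i]_+-1)^2+([b-w_i]_+-1)^2+2[b]_+^2 .$$

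If one of the first two brackets vanishes, then $G_i\ge1$. Otherwise $b>0$ and $G_i\ge2(b-1)^2+2b^2\ge1$. So total error at most $h$ forces $G_i=1$ for all $i$, and $|\langle a,w\rangle|\le-b$. In particular $b\le0$, and then $G_i=1$ gives $|w_i|=1-b$. The sign vector $\sigma=w/(1-b)$ satisfies $|\langle a,\sigma\rangle|\le-b/(1-b)<1$. Since $\langle a,\sigma\rangle$ is an integer, it is $0$.

**Two units, zero error.** To the starting samples add $(0,0)$ and $(\pm2e_1,2)$. If $\sigma$ is a solution, then $[\langle\sigma,x\rangle]_++[-\langle\sigma,x\rangle]_+$ fits every sample.

Conversely, suppose a sum $f$ of two units fits every sample. Since $f(0)=0$, both biases are at most $0$. Neither unit can then be positive at both $e_i$ and $-e_i$. So one unit has values $(1,0)$ at these two points, and the other has values $(0,1)$.

A unit $u$ with bias $b\le0$ satisfies $u(2x)=2u(x)-b$ whenever $u(x)>0$. Hence $f(\pm2e_1)=2$ forces both biases to be $0$. The two weight vectors are then $\sigma$ and $-\sigma$ for some sign vector $\sigma$, and $f(a)=0$ gives $\langle a,\sigma\rangle=0$. Deciding whether a sum of two ReLUs can fit given samples exactly is therefore NP-hard.
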